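# Dense exponential random graphs to all orders: edge counts, normalizing constants and phase selection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the normalizing constant of a dense exponential random graph model (ERGM), and the point probabilities of its edge count, with relative error $O(n^{-r})$ for every $r$. The result covers all ferromagnetic models, including critical points and phase coexistence. It also covers couplings of any sign under a strict replica symmetry condition. We deduce local limit theorems in every regime and the weights of coexisting phases. In particular, on the whole transition curve of the edge–triangle model, the denser phase has probability $e^{-\Theta(n)}$.

## 1. Known results and what is new

Mukherjee and Xu [MX] found the limit law of the edge count in the ferromagnetic two-star model. It is Gaussian within each phase, except at the critical point, where its density is proportional to $\exp(-\zeta^2/2-\zeta^4/24)$. The best results I know for other ferromagnetic models are the following.

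* **Normalizing constant.** Chatterjee and Diaconis [CD] found $\log Z_n$ up to $o(n^2)$. Chatterjee and Dembo [CDe] obtained an error $O(n^{2-c})$.
* **Noncritical parameters.** Central limit theorems are proved in [BCM, FLSZ, W], and within each coexisting phase in [MW]. Optimal rates and small signed perturbations of subcritical models are treated in [LLL].
* **Local and conditional limits.** In the subcritical region, Fang, Liu, Su and Wang [FLSW] prove a local limit theorem with error $O(n^{-9/8})$, and a CLT for two-stars given the edge count. They conjecture a conditional CLT for general subgraphs, and leave open what happens beyond that region.
* **Critical parameters.** Liu, Shao, Shi and Xu [LSSX] treat the edge–triangle model. Miao and Zhao [MZ] treat a unique maximizer of any order $2k\ge4$. They obtain non-Gaussian limits at rate $n^{-1/k}$, whose optimality they leave open, and Gaussian limits at rate $n^{-1/(2k-1)}$.

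This paper proves the following new results.

1. Expansions to all orders for the normalizing constant and the law of the edge count (Theorems 1 and 3).
2. The weights of coexisting phases (Theorem 4).
3. Local limit theorems in all regimes, including critical cases outside [MZ], and a criterion for optimality of the rate $n^{-1/k}$ (Theorem 5). For the model of [MX], the rate is $1/n$ at all real parameters (Corollary 6).
4. The conditional CLT for all subgraphs, and a criterion for two models to be distinguishable from one sample (Theorem 7).

The first coefficient $f_1$ below is not a new formula: it occurs in [MZ] as a drift correction near a critical density. The special role of two-stars and triangles appears in [DF, FLSW].

The proof follows the scheme of a priori bounds, loop equations and interpolation used for random matrices [BG]. Lemma 9 uses correlation rounding as in [JKR]. Conditioning on all but a few rows, as in Lemma 10, is also used in [LSSX, MZ].

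## 2. Results

### 2.1 A fixed number of edges

Write $N=\binom n2$, $q=1-p$, and
$$h(p)=-p\log p-q\log q,\qquad I_p(x)=x\log\frac xp+(1-x)\log\frac{1-x}q .$$
Pattern graphs $F,H$ are simple and have no isolated vertices. They have $v(F)$ vertices and $e(F)$ edges. The two-star is $\wedge$ and the triangle is $\triangle$. For a symmetric $n\times n$ matrix $X$, let $\tau(F,X)$ be the average of $\prod_{xy\in F}X_{\phi(x)\phi(y)}$ over injections $\phi:V(F)\to[n]$.

Fix patterns $H_1,\dots,H_d$ with $e_i=e(H_i)\ge1$. For $\beta\in\mathbb R^d$ and graphs $G$ on $[n]$, put
$$\mathcal H_\beta(G)=N\sum_i\beta_i\tau(H_i,G),\qquad Z_{n,m}(\beta)=\sum_{e(G)=m}\exp\mathcal H_\beta(G).$$

For a graphon $W$, let $T_\beta(W)=\sum_i\beta_i\,t(H_i,W)$, where $t$ is the homomorphism density, and let $I_p(W)=\iint I_p(W(x,y))$. Let $\kappa(\beta,p)$ be the least $\kappa\ge0$ such that
$$T_\beta(W)-T_\beta(p)\le\kappa\, I_p(W)\quad\text{whenever }\iint W=p .$$
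The *strictly replica symmetric region* is
$$\mathcal R=\{(\beta,p)\in\mathbb R^d\times(0,1):\kappa(\beta,p)<1\}.$$

With $\operatorname{sub}(F,H)$ the number of copies of $F$ in $H$, define
$$c_F=\sum_i\beta_i\operatorname{sub}(F,H_i)\,p^{e_i-e(F)},\qquad a=c_\wedge,\qquad b=3c_\triangle,\qquad\lambda=apq .$$

**Theorem 1.** *The set $\mathcal R$ is open, and $\lambda<1$ on it. There are real-analytic functions $f_1,f_2,\dots$ on $\mathcal R$ such that, for every $r\ge1$ and with $p=m/N$,*
$$\log Z_{n,m}(\beta)=\log\binom Nm+NT_\beta(p)+\sum_{j=1}^{r+1}n^{2-j}f_j(\beta,p)+O(n^{-r}),$$
*uniformly for $(\beta,p)$ in compact subsets of $\mathcal R$. The first coefficient is*
$$f_1=-\tfrac12\log(1-\lambda)-\tfrac12\lambda+\tfrac1{12}b^2(pq)^3 .$$

For $j\ge2$ we give no closed form. Each $f_j$ is obtained from a finite recursion and one integral of a rational function.

The hypothesis is sharp up to the boundary $\kappa=1$. If $\kappa>1$, the large deviation principle for $G(n,m)$ [DL] shows that the formula already fails at order $n^2$.

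### 2.2 The unconditioned model

A *model* is a sequence of laws $P_n(G)=Z_n^{-1}\exp\mathcal H_{\beta(n)}(G)$, where $\beta(n)=\beta+\dot\beta/n+\cdots$ is a convergent power series in $1/n$. This includes the usual normalizations. For homomorphism densities, add the quotients of the $H_i$ to the list of patterns.

Put $L(p)=T_\beta(p)+h(p)$. Its maximizers form a finite set $\mathcal M\subset(0,1)$. We assume:

**(S)** Every maximizer of $T_\beta(W)+\iint h(W)$ is constant, and $(\beta,p)\in\mathcal R$ for all $p\in\mathcal M$.

**Proposition 2.** *Condition (S) holds in each of these cases:*

* *the model is ferromagnetic, meaning $\beta_i\ge0$ whenever $e_i\ge2$;*
* *the patterns are the edge and the two-star, with arbitrary real coefficients;*
* *$\sum_i|\beta_i|e_i(e_i-1)<4$.*

**Theorem 3.** *Assume (S), and let $U=\{p:(\beta,p)\in\mathcal R\}$. There are analytic functions $g_j$ on $U$, with*
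$$g_1(p)=f_1(\beta,p)+\tfrac12T_{\dot\beta}(p),$$
*for which the following holds. Let $J\subset U$ be any compact neighbourhood of $\mathcal M$, let $r\ge1$, and put*
$$w_r(p)=(2\pi Npq)^{-1/2}\exp\Big\{NL(p)+\sum_{j=1}^{r+1}n^{2-j}g_j(p)\Big\}.$$
*Then $P_n(e(G)/N\notin J)=O(e^{-cn^2})$ and, uniformly for $m/N\in J$,*
$$P_n(e(G)=m)=\frac{w_r(m/N)}{Z_n}\,(1+O(n^{-r})),\qquad Z_n=(1+O(n^{-r}))\sum_{m'/N\in J}w_r(m'/N).$$

For $p\in\mathcal M$, *phase $p$* is the event $|e(G)/N-p|\le\eta$, where $\eta>0$ is small and fixed.

**Theorem 4 (phase weights).**

*(a) Assume (S) and $L''<0$ on $\mathcal M$. For each $p\in\mathcal M$,*
$$Z_nP_n(\text{phase }p)=\frac{1+O(1/n)}{\sqrt{pq|L''(p)|}}\exp\Big\{NL(p)+ng_1(p)+g_2(p)+\frac{g_1'(p)^2}{|L''(p)|}\Big\}.$$
*Hence exactly those phases that maximize $g_1$ on $\mathcal M$ keep positive probability.*

*(b) Consider the edge–triangle model, with Hamiltonian $\gamma e(G)+\frac\alpha n\#\{\text{triangles}\}$ and $\alpha>0$. At every point of its transition curve [RY], where $\mathcal M=\{p_-<p_+\}$,*
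$$P_n(\text{phase }p_+)\sim Ce^{-c_*n},\qquad c_*=g_1(p_-)-g_1(p_+)\ge\frac{\alpha(p_+^3-p_-^3)}{16},$$
*with $C>0$. Both phases keep positive probability when $\gamma$ is replaced by $\gamma+\frac{2c_*}{(p_+-p_-)n}$.*

By contrast, in the mean-field approximation of [BCM], both phases survive on the curve itself.

Let $Y_n$ take values in a lattice of mesh $\Delta_n=O(\varepsilon_n)$. We say that $Y_n$ has *local limit $\varphi$ at rate $\varepsilon_n$* if, at all lattice points,
$$|\Delta_n^{-1}P(Y_n=y)-\varphi(y)|\le C\varepsilon_ne^{-|y|}.$$
For the densities below, this implies the same rate in the Kolmogorov and Wasserstein distances.

Fix $p_*\in\mathcal M$. Define $k,j\ge1$, $A>0$ and $B\neq0$ by
$$L(p_*+x)-L(p_*)\sim-2Ax^{2k},\qquad g_1(p_*+x)-g_1(p_*)\sim Bx^j\qquad(x\to0),$$
with $j=\infty$ if $g_1$ is locally constant. Put
$$\psi_n(x)=N[L(p_*+x)-L(p_*)]+n[g_1(p_*+x)-g_1(p_*)].$$

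**Theorem 5 (local limits).** *Assume (S). Condition on phase $p_*$, and let $X=e(G)/N-p_*$.*

*(a) If $j\ge k$, then $n^{1/k}X$ has local limit proportional to $\exp(-Ay^{2k}+\mathbf 1_{j=k}By^k)$ at rate $n^{-1/k}$. If $k\ge2$ and $L^{(2k+1)}(p_*)\ne0$, the Kolmogorov and Wasserstein distances are of exactly this order.*

*(b) If $j<k$, $j$ is even and $B<0$, then $n^{1/j}X$ has local limit proportional to $\exp(By^j)$ at rate $n^{-1/j}$.*

*(c) In the remaining cases, take a sign $\varsigma$ with $B\varsigma^j>0$. On that side of $0$, the function $\psi_n$ has a unique maximizer*
$$x_n\sim\varsigma\,\big(j|B|/(2kAn)\big)^{1/(2k-j)}.$$
*Given $\varsigma X>0$, the variable $|\psi_n''(x_n)|^{1/2}(X-x_n)$ has a standard normal local limit at rate $n^{-(k-j)/(2k-j)}$. If $j$ is odd, this event has probability $1-O(e^{-n^c})$.*

For $k=1$, point probabilities are approximated with error $O(n^{-2})$, against $O(n^{-9/8})$ in [FLSW]. The cases $2\le j<k$ are not covered by [MZ]. For $j=1$ and $k\ge3$, the scaling in (c) gives a better rate than theirs.

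The optimality criterion in (a) applies to the quartic edge–triangle limits of [LSSX], because there $L^{(5)}(2/3)=h^{(5)}(2/3)\ne0$. So the non-Gaussian rate of [MZ] cannot be improved in general.

The model of [MX] has Hamiltonian
$$N\Big[\theta\,\tfrac{n-2}{n-1}\,\tau(\wedge,2G-1)+\gamma\,\tau(K_2,2G-1)\Big].$$
They assume $\theta>0$ and prove convergence in distribution.

**Corollary 6 (two-star model).** *Theorem 3 holds for all $(\theta,\gamma)\in\mathbb R^2$. With $t=2p-1$, up to additive constants,*
$$L=\theta t^2+\gamma t+h(p),\qquad g_1=-\tfrac12\log(1-\lambda),\qquad\lambda=\theta(1-t^2).$$
*If $(\theta,\gamma)\ne(\frac12,0)$, then in each phase $p$ the variable $n(e(G)/N-p)$ has local limit*
$$\mathcal N\Big(-\frac{t\lambda}{(1-\lambda)(1-2\lambda)},\ \frac{1-t^2}{2(1-2\lambda)}\Big).$$
*At $(\frac12,0)$, the variable $2\sqrt n\,(e(G)/N-\frac12)$ has local limit proportional to $e^{-\zeta^2/2-\zeta^4/24}$. The rate is $1/n$ in all cases.*

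**Theorem 7.** *(a) Let $(\beta(n),m/N)$ be any sequence converging to a point of $\mathcal R$. Condition on $e(G)=m$, and put $p=m/N$ and $\xi=G-p$. With $\lambda,b$ evaluated at $(\beta(n),p)$, the variables*
$$\sqrt n\Big(n\tau(\wedge,\xi)-\frac{pq\lambda}{1-\lambda}\Big),\qquad\sqrt n\Big(n\tau(\triangle,\xi)-b(pq)^3\Big)$$
*converge to independent centred Gaussians. Their variances are the limits of $2(pq)^2/(1-\lambda)^2$ and $6(pq)^3$. For every pattern $H$,*
$$\tau(H,G)=p^{e(H)}+\sum_{F\in\{\wedge,\triangle\}}\operatorname{sub}(F,H)\,p^{e(H)-e(F)}\tau(F,\xi)+o_P(n^{-3/2}).$$

*(b) Take two models satisfying (S), each with a unique maximizer $p$ and $L''(p)<0$. They are mutually contiguous if their triples $(p,a,b)$ agree, and asymptotically singular otherwise. The triple can be estimated from one graph at rates $(n^{-1},n^{-1/2},n^{-1/2})$.*

Part (a) gives the conditional CLT for general subgraphs proposed in [FLSW, Conjecture 1.1], on all of $\mathcal R$.

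## 3. The variational region

If $W=p+\xi$ and $\iint\xi=0$, expanding products gives
$$T_\beta(W)-T_\beta(p)=\sum_{e(F)\ge2}c_F\,t(F,\xi),\qquad|t(F,\xi)|\le\|\xi\|_2^2\le\tfrac12I_p(W).\tag{1}$$
The two inequalities are Cauchy–Schwarz and Pinsker.

**Lemma 8.** *The function $\kappa$ is upper semicontinuous, so $\mathcal R$ is open. Moreover,*
$$\Phi(x):=\tfrac12\sum_{j\ge2}c_{K_{1,j}}x^j\le\kappa\,I_p(p+x)\qquad(-p\le x\le q).$$
*In particular, $\lambda\le\kappa$.*

*Proof.* Fix a small $\eta>0$. Take $p'$ so close to $p$ that $(1-\eta)p'\le p$ and $(1-\eta)(1-p')\le q$. If $W'=p'+\xi$ is a graphon of density $p'$, then $W=p+(1-\eta)\xi$ is a graphon of density $p$. Comparing second derivatives in $x$ shows that $I_p(p+(1-\eta)x)\le I_{p'}(p'+x)$. By (1),
$$\kappa(\beta',p')\le\kappa(\beta,p)+\tfrac12\sum_{e(F)\ge2}\big|c_F(\beta',p')-(1-\eta)^{e(F)}c_F(\beta,p)\big|.$$
Let $(\beta',p')\to(\beta,p)$ and then $\eta\to0$. This proves semicontinuity.

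Next take $S\subset[0,1]$ of measure $\epsilon$. Let $\xi$ equal $0$ on $S^2$, equal $x$ between $S$ and $S^c$, and equal $-2\epsilon x/(1-\epsilon)$ on $(S^c)^2$. Then $\iint\xi=0$ and $I_p(W)=2\epsilon I_p(p+x)+O(\epsilon^2)$.

For $e(F)\ge2$, we have $t(F,\xi)=\epsilon x^j+O(\epsilon^2)$ if $F=K_{1,j}$, and $t(F,\xi)=O(\epsilon^2)$ otherwise. Letting $\epsilon\to0$ gives the inequality. Letting $x\to0$ then gives $\lambda\le\kappa$. ∎

*Proof of Proposition 2.* Condition (S) holds whenever $\kappa(\beta,p)<1$ for all $p$. For a nonpositive two-star coefficient, $\kappa=0$ because $t(\wedge,\xi)\ge0$. In the third case, Taylor's formula along $p+s\xi$ gives $|t(H_i,W)-p^{e_i}|\le\binom{e_i}2\|\xi\|_2^2$, so $\kappa<1$.

It remains to treat ferromagnetic models with $\beta_i>0$ for some $e_i\ge2$. Let $W$ have density $p\in(0,1)$, and let $H$ have $k\ge2$ edges. Let $W_1,\dots,W_k$ be the values of $W$ on the edges of a uniformly placed copy of $H$. By the AM–GM inequality,
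$$\prod_jW_j\le\frac1k\Big[2(W_1W_2)^{k/2}+\sum_{j\ge3}W_j^k\Big].$$
The covariance of $W_1^{k/2}$ and $W_2^{k/2}$ is at most $\frac12\operatorname{Var}W^{k/2}$. It vanishes for disjoint edges, and for adjacent edges the bound follows from the Hoeffding decomposition. Also,
$$\operatorname{Cov}(W^{k/2},W)=\iint(W^{k/2}-p^{k/2})(W-p)\ge p^{k/2-1}\operatorname{Var}W,$$
so $\operatorname{Var}W^{k/2}\ge p^{k-2}\operatorname{Var}W$. Hence $t(H,W)\le\iint W^k-k^{-1}p^{k-2}\operatorname{Var}W$.

Summing over the patterns gives, for some $c=c(p)>0$,
$$T_\beta(W)-T_\beta(p)\le D-c\operatorname{Var}W,\qquad D:=\iint T_\beta(W(x,y))-T_\beta(p).$$
Therefore $T_\beta(W)+\iint h(W)\le\max L-c\operatorname{Var}W$, so all maximizers are constant.

If $p\in\mathcal M$, the inequality $\iint L(W)\le L(p)$ says that $D\le I_p(W)$. Taylor's formula gives $D\le C\operatorname{Var}W$ for some $C>c$. Thus $\kappa(\beta,p)\le1-c/C$. ∎

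## 4. A priori estimates

In Sections 4 and 5, $p=m/N$ and $(\beta,p)$ ranges over a compact subset of $\mathcal R$. All bounds are uniform on this set, and $n$ is large. By Lemma 8, $\kappa\le\kappa_0<1$ there.

Let $P$ be the model conditioned on $e(G)=m$, and let $P_0$ be the uniform law on such graphs. Both are invariant under relabelling the vertices. Put $\xi_{uv}=G_{uv}-p$ for $u\ne v$ and $\xi_{uu}=0$. For every graph $G$, define
$$\mathcal K(G)=N\sum_{e(F)\ge2}c_F\,\tau(F,\xi).$$
When $e(G)=m$, we have $\sum_e\xi_e=0$ and $\mathcal H_\beta=NT_\beta(p)+\mathcal K$. Hence
$$Z_{n,m}=\binom Nm\exp\{NT_\beta(p)\}\,E_0e^{\mathcal K}.\tag{2}$$

Let $\|\xi\|_\square=n^{-2}\max_{f,g\in[-1,1]^n}|f^{\mathsf T}\xi g|$. We use the following standard bound.

**Counting bound.** Prescribe the images of some vertices of $F$. Average the product of $\xi$ over the edges of $F$, with the other vertices placed injectively in a set $V$ of size $n-O(1)$. If some edge joins two averaged vertices, the result is $O(\|\xi|_{V\times V}\|_\square+1/n)$. To see this, fix all images except those of the two ends of that edge.

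**Lemma 9.** $P(\|\xi\|_\square>n^{-1/8})\le\exp(-cn^{7/4})$.

*Proof.* We first show, using only $\kappa\le1$, that
$$\log E_0e^{\mathcal K}\le Cn^{5/3}.\tag{3}$$

Let $v_0=\max_iv(H_i)$. Let $\mathcal F_k$ be generated by the pairs meeting $[k]$. The conditional Shannon entropy $\sigma_k=\operatorname{Ent}(G_{n-1,n}\mid\mathcal F_k)$ is nonincreasing in $k$ and lies in $[0,\log2]$. So some $k\le n^{2/3}$ satisfies $\sigma_k-\sigma_{k+v_0}=O(n^{-2/3})$. Put $X=E[G\mid\mathcal F_k]$.

Consider a copy of $H_i$ in $K_n$ avoiding $[k]$, and one of its edges $e$. Every other edge of the copy meets the set of its vertices outside $e$. By symmetry, the mutual information between $G_e$ and the other edges, given $\mathcal F_k$, is therefore at most $\sigma_k-\sigma_{k+v_0}$. The chain rule and Pinsker's inequality give
$$\Big|E\prod G_e-E\prod X_e\Big|=O(n^{-1/3}),$$
with products over the copy. Only a fraction $O(n^{-1/3})$ of all copies meet $[k]$, and the pairs meeting $[k]$ have entropy at most $kn\log2$. Consequently,
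$$\log Z_{n,m}=\operatorname{Ent}(G)+E\mathcal H_\beta(G)\le E\Big[\sum_eh(X_e)+\mathcal H_\beta(X)\Big]+O(n^{5/3}).$$

Let $W$ be the step graphon of $X$, with value $p$ on the diagonal blocks. Its density is exactly $p$. The bracket equals
$$N[h(p)-I_p(W)+T_\beta(W)]+O(n)\le N[h(p)+T_\beta(p)]+O(n).$$
With (2), this proves (3).

Choose $\eta>0$ with $(1+\eta)\kappa_0\le1$, and apply (3) to $(1+\eta)\beta$. Since $E_0\tau(H_i,G)=p^{e_i}+O(1/N)$, Jensen's inequality gives $E_0e^{\mathcal K}\ge c$. By Hölder's inequality, every event $\mathcal E$ satisfies
$$P(\mathcal E)\le\exp(Cn^{5/3})\,P_0(\mathcal E)^{\eta/(1+\eta)}.$$
Finally, $P_0$ is $G(n,p)$ conditioned on an event of probability at least $1/(N+1)$. Hoeffding's inequality and a union bound over the $4^n$ pairs of sign vectors give $P_0(\|\xi\|_\square>n^{-1/8})\le\exp(-cn^{7/4})$. The lemma follows because $7/4>5/3$. ∎

Put $D_u=n^{-1}\sum_w\xi_{uw}$ and $D_{uv}=n^{-1}\sum_w\xi_{uw}\xi_{vw}$.

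**Lemma 10.** *With probability at least $1-e^{-\sqrt n}$, we have $\|\xi\|_\square\le n^{-1/8}$ and $|D_u|+|D_{uv}|\le Cn^{-1/16}$ for all $u\ne v$.*

*Proof.* Let $\Psi(x)=I_p(p+x)-\Phi(x)$. By Lemma 8, there are constants $c_0,C_0>0$ with $c_0x^2\le\Psi(x)\le C_0x^2$. Fix an integer $k\ge2C_0/c_0$ and a set $S$ of $k$ vertices. Write $n'=n-k$.

Condition on all pairs except those between $S$ and $S^c$. Suppose that $\xi$ restricted to $S^c$ has cut norm at most $n^{-1/8}$. For $u\in S$, put
$$x_u=\frac1{n'}\sum_{w\notin S}\xi_{uw}=D_u+O(1/n).$$
The mean $\bar x$ of the $x_u$ is fixed by the conditioning, since $e(G)=m$.

Split the embeddings in $\mathcal K$ according to how they meet $S$.

* Those avoiding $S$ contribute a constant.
* Those with at least two vertices in $S$ contribute $O(1)$.
* Those with exactly one vertex in $S$ contribute $O(n^{7/8})$ by the counting bound, unless $F$ is a star centred at that vertex.

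Thus
$$\mathcal K=\text{const}+n'\sum_{u\in S}\Phi(x_u)+O(n^{7/8}).\tag{4}$$

There are $\exp\{n'h(p+x_u)+O(\log n)\}$ rows with a given value of $x_u$, and $h(p+x)=h(p)+h'(p)x-I_p(p+x)$. Since $\bar x$ is fixed, the conditional probability of a feasible vector $(x_u)$ is proportional to
$$\exp\Big\{-n'\sum_u\Psi(x_u)+O(n^{7/8})\Big\}.$$
There are at most $n^k$ feasible vectors, and one of them has $|x_u-\bar x|\le1/n'$ for all $u$. Comparing with that vector shows that, outside conditional probability $\exp(-n^{7/8})$,
$$c_0\sum_{u\in S}x_u^2\le C_0k\bar x^2+Cn^{-1/8}.\tag{5}$$

Now condition also on $(x_u)$. By (4), the rows have density $\exp O(n^{7/8})$ with respect to independent uniform subsets of the prescribed sizes. Hoeffding's inequality for the hypergeometric law shows that, outside probability $\exp(-n^{7/8})$,
$$|D_{uv}-x_ux_v|\le Cn^{-1/16}\qquad(u\ne v\text{ in }S).\tag{6}$$

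By Lemma 9 and a union bound, with probability at least $1-e^{-\sqrt n}$ the cut norm bound holds and (5), (6) hold for every $S$.

On this event, $\sum_u|D_u|\le n\|\xi\|_\square\le n^{7/8}$. So at least half of the vertices $w$ have $|D_w|\le2n^{-1/8}$. Given any $u$, let $S$ consist of $u$ and $k-1$ such vertices. Then (5) gives
$$c_0x_u^2\le C_0x_u^2/k+O(n^{-1/8}).$$
By the choice of $k$, $D_u=O(n^{-1/16})$. Now (6) bounds $D_{uv}$. ∎

### Local fields and the swap identity

For a pair $e=uv$, let $\delta_e=\mathcal K(G\cup e)-\mathcal K(G\setminus e)$. By multilinearity,
$$\delta_{uv}=\tfrac12\sum_{e(F)\ge2}c_F\sum_{(x,y)}\tau_{uv}(F-xy).\tag{7}$$
Here $(x,y)$ runs over the oriented edges of $F$. The term $\tau_{uv}(F-xy)$ averages the product of $\xi$ over the remaining edges, over injections of $V(F)$ with $x\mapsto u$ and $y\mapsto v$.

Call $F-xy$ a *piece*, call $x,y$ its *roots*, and call its other vertices *free*. A piece has at least one edge. Each of its edges has a free endpoint, and each free vertex lies on an edge. The pieces with exactly one free vertex contribute to (7) the amount
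$$\frac1{n-2}\sum_{w\ne u,v}\big(a\xi_{uw}+a\xi_{vw}+b\xi_{uw}\xi_{vw}\big).\tag{8}$$

A piece with an edge between free vertices obeys the counting bound. Any other piece equals, up to $O(1/n)$, a nonempty product of factors $D_u,D_v,D_{uv}$. Therefore Lemma 10 gives
$$|\delta_e|\le C\ \text{ always},\qquad P\big(\max_e|\delta_e|>Cn^{-1/16}\big)\le e^{-\sqrt n}.\tag{9}$$

Let $e\ne e'$, and let $f$ depend on neither $G_e$ nor $G_{e'}$. Then
$$E\big[fG_e(1-G_{e'})\exp(-\delta_e)\big]=E\big[fG_{e'}(1-G_e)\exp(-\delta_{e'})\big].$$
Indeed, up to the same normalization, both sides sum $f\exp\mathcal K$ over the graphs with $m-1$ edges that contain neither pair. With $\rho_e=1-\exp(-\delta_e)$, this becomes
$$E[f(\xi_e-\xi_{e'})]=E\big[f\{G_e(1-G_{e'})\rho_e-G_{e'}(1-G_e)\rho_{e'}\}\big].\tag{10}$$

Place $F$ in $K_n$, and put $\xi^F=\prod_{e\in F}\xi_e$ and $\mu_F=E\xi^F$, with $\mu_\emptyset=1$. By symmetry, $\mu_F=E\tau(F,\xi)$.

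**Lemma 11.** *For each fixed $F$, $\mu_F=O(n^{-v(F)/64})$.*

*Proof.* Let $\ell=\lfloor n^{1/32}\rfloor$. Take a pair $e\subset[\ell]$ and an event $\mathcal E$ determined by the other pairs in $[\ell]$. Average (10), with $f=\mathbf 1_{\mathcal E}$, over the pairs $e'\not\subset[\ell]$. The average of $\xi_{e'}$ is $O(\ell^2/N)$, because the sum over all pairs vanishes. By (9),
$$|P(\mathcal E,G_e=1)-pP(\mathcal E)|\le Cn^{-1/16}P(\mathcal E)+Ce^{-\sqrt n}.$$

Let $P_*$ be the law of $G(\ell,p)$, and reveal the pairs in $[\ell]$ one at a time. For every graph $g$ on $[\ell]$,
$$P(G|_{[\ell]}=g)\le(1+Cn^{-1/16})^{\ell^2}P_*(g)+C\ell^2e^{-\sqrt n}\le C'P_*(g).$$
The last step uses $\ell^2\le n^{1/16}$ and $P_*(g)\ge e^{-C\ell^2}$.

Under $P_*$, products of $\xi$ over distinct edge sets are orthogonal. Hence $E_*\tau(F,\xi)^2=O(\ell^{-v(F)})$, and
$$|\mu_F|\le E\,|\tau(F,\xi|_{[\ell]})|=O(\ell^{-v(F)/2}).\qquad∎$$

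## 5. The recursion and the proof of Theorem 1

Write $F'\succ F$ if $v(F')\ge v(F)$ and $e(F')\ge e(F)$, with at least one inequality strict.

**Lemma 12.** *For every nonempty $F$ there are polynomials $\mu_{F,j}$ in $\beta$, $p$ and $(1-\lambda)^{-1}$ such that, for all $r$,*
$$\mu_F=\sum_{1\le j<r}\mu_{F,j}\,n^{-j}+O(n^{-r}).$$
*Moreover, $\mu_{\wedge,1}=pq\lambda/(1-\lambda)$ and $\mu_{\triangle,1}=b(pq)^3$, while $\mu_{F,1}=0$ for all other $F$.*

*Proof.* **Step 1: a triangular system.** We claim that, for every nonempty $F$ and every $r\ge1$,
$$(1-\lambda_F)\mu_F=\sum_{F'\succ F}A_{F'}\mu_{F'}+\frac1n\sum_{F'}B_{F'}(n)\mu_{F'}+O(n^{-r}).\tag{11}$$
Here $\lambda_F\in\{0,\lambda\}$ and both sums are finite. The $A_{F'}$ are polynomials in $\beta,p$. The $B_{F'}(n)$ are polynomials in $\beta,p$ whose coefficients are rational functions of $n$, bounded as $n\to\infty$.

Repeated pairs are always removed using $\xi_e^2=pq+(q-p)\xi_e$. Isolated vertices are discarded.

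*Case 1: $F=F_0\sqcup K_2$ has an isolated edge.* Multiply $\sum_e\xi_e=0$ by $\xi^{F_0}$ and take expectations. With $n_0=n-v(F_0)$,
$$\binom{n_0}2\mu_F+n_0\sum_{u\in V(F_0)}\mu_{F_0^u}+\sum_{e\subset V(F_0)}E[\xi^{F_0}\xi_e]=0,\tag{12}$$
where $F_0^u$ is $F_0$ with a new pendant edge at $u$. This has the form (11), with $\lambda_F=0$ and an empty first sum.

*Case 2: $F$ has no isolated edge.* Choose an edge $e=uv$ of $F$ with $\deg_Fu\ge2$, and a pair $e'$ disjoint from $V(F)$. Apply (10) with $f=\xi^{F-e}$. The left side is $\mu_F-\mu_{(F-e)\sqcup K_2}$, and $(F-e)\sqcup K_2\succ F$.

On the right side, replace each $\rho$ by its Taylor polynomial of degree $16r$ in $\delta$. By (9), the error is $O(n^{-r})$. Substitute $G=p+\xi$ and use (7). Each resulting term is a polynomial in $\beta,p$ times the expected product of:

* $\xi^{F-e}$;
* the product of $\xi$ over a subset of $\{e,e'\}$;
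* one or more independently placed pieces, all rooted at $e$ or all rooted at $e'$.

Classify the placements by which free vertices coincide with each other, and which land on given vertices of $V_0=V(F)\cup e'$. Define the *defect* of a class as the number of free vertices minus the number of their distinct images outside $V_0$.

The probability of a class of defect $s$ is a ratio of products of falling factorials in $n$, and equals $n^{-s}(1+O(1/n))$. Within a class, the expectation is a fixed combination of moments $\mu_{F'}$ with polynomial coefficients. So everything belongs to the second sum in (11), except the leading parts of the classes of defect zero.

At defect zero, $F'$ is the edge-disjoint union of $F-e$, the pieces, and the subset of $\{e,e'\}$. Deleting $e$ loses one edge, and loses a vertex only if $v$ is a leaf. The pieces add at least one edge and at least one new vertex. Hence $v(F')\ge v(F)$ and $e(F')\ge e(F)$.

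Equality holds in both exactly when $v$ is a leaf, the subset is empty, and there is a single piece consisting of one pendant edge at $u$. In that case $F'\cong F$, and by (8) its total coefficient is $pq\cdot a=\lambda$. Moving this term to the left proves (11), with $\lambda_F=\lambda\mathbf 1\{v\text{ is a leaf}\}$.

**Step 2: solving the system.** We use induction on $r$. The case $r=0$ is trivial. Suppose that all moments have expansions with error $O(n^{-(r-1)})$. Then the second sum in (11), including its factor $1/n$, has an expansion with error $O(n^{-r})$ and no constant term.

If $v(F)\ge64r$, Lemma 11 gives $\mu_F=O(n^{-r})$. Only finitely many graphs remain. Equation (11) gives their expansions by downward induction along $\succ$, since $1-\lambda_F\ge1-\kappa_0$.

The coefficients do not depend on $r$. Indeed, they are continuous, and every $p$ is a limit of ratios $m/N$ as $n\to\infty$, so two such expansions agree term by term.

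**Step 3: the first coefficient.** We now know that $\mu_{F'}=O(1/n)$ for nonempty $F'$. So at order $1/n$, only $F'=\emptyset$ matters in the second sum of (11). In Case 1, equation (12) gives $\mu_F=O(n^{-2})$.

In Case 2, the empty graph can arise at order $1/n$ only from a class of defect one in which no pair occurs exactly once. The edges of $F-e$ must be repeated, so some free vertex lands in $V(F)$. Any further free vertex would have an image of its own outside $V_0$, and its edges would occur once. Hence there is a single piece with a single free vertex, and its edges are exactly those of $F-e$. It must be rooted at $e$. Thus $v(F)=3$.

Downward induction now gives $\mu_{F,1}=0$ whenever $v(F)\ge4$.

By (8), the contribution of the empty graph is $a(pq)^2/n+O(n^{-2})$ for $F=\wedge$, and $b(pq)^3/n+O(n^{-2})$ for $F=\triangle$. For these two graphs, every $F'$ in the first sum of (11) has at least four vertices. For $\triangle$ this is automatic. For $\wedge$, the leaf outside $e$ remains a leaf, so $F'$ is not a triangle. The stated values follow. ∎

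*Proof of Theorem 1.* Lemma 8 shows that $\mathcal R$ is open and that $\lambda<1$ on it. Since $\kappa(s\beta,p)=s\kappa(\beta,p)$, the points $(s\beta,p)$ with $0\le s\le1$ also stay in a compact subset of $\mathcal R$. Differentiating $\log E_0e^{s\mathcal K}$ in $s$ gives
$$\log E_0e^{\mathcal K}=N\sum_{e(F)\ge2}c_F(\beta,p)\int_0^1\mu_F(s\beta,p)\,ds .$$
Insert Lemma 12 and use (2). With $\mu_{F,0}=0$, this gives the expansion, with
$$f_j=\frac12\sum_{e(F)\ge2}c_F\int_0^1(\mu_{F,j}-\mu_{F,j-1})(s\beta,p)\,ds .$$
These functions are analytic because $1-s\lambda>0$ for $0\le s\le1$. Finally,
$$f_1=\frac12\int_0^1\Big[\frac{s\lambda^2}{1-s\lambda}+\frac{s\,b^2(pq)^3}3\Big]ds,$$
which is the stated formula. ∎

## 6. Proofs of the consequences

### Proof of Theorem 3

Theorem 3.2 of [CD] says the following. Under the weights $\exp\{\frac{n^2}2T_\beta(G)\}$, the probability that $G$ lies outside a fixed cut-metric neighbourhood of the maximizers of $T_\beta(W)+\iint h(W)$ is $O(e^{-cn^2})$.

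Our Hamiltonian differs from this one by $O(n)$. So (S) gives $P_n(e(G)/N\notin J)=O(e^{-cn^2})$.

For $m/N\in J$, apply Theorem 1 at $\beta(n)$. Expand $T_{\beta(n)}$ and each $f_j(\beta(n),p)$ in powers of $1/n$, and use Stirling's series for $\binom Nm$. This defines the $g_j$ and gives $Z_{n,m}(\beta(n))=w_r(m/N)(1+O(n^{-r}))$. Summing over $m$ completes the proof. ∎

### Proof of Theorem 5

We use an elementary form of Laplace's method. Let $\varepsilon_n$ be a negative power of $n$. Consider weights $e^{-V_n(y)}$, possibly zero, on a lattice of mesh $\Delta_n=O(\varepsilon_n)$. Let $V$ be a polynomial tending to $+\infty$ at both ends. Suppose that
$$V_n(y)\ge cy^2-C\ \text{ for all }y,\qquad|V_n(y)-V(y)|\le C\varepsilon_n(1+|y|)^C\ \text{ for }|y|\le n^c.\tag{13}$$
Then $|e^{-V_n}-e^{-V}|\le C\varepsilon_ne^{-|y|}$. By a Riemann sum estimate, the total weight is $\Delta_n^{-1}\big(\int e^{-V}+O(\varepsilon_n)\big)$. So the normalized weights have local limit proportional to $e^{-V}$ at rate $\varepsilon_n$.

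By Theorem 3, the weight of $X=x$, for $|x|\le\eta$, is
$$w_1(p_*)\exp\{\psi_n(x)+\chi(x)+O(1/n)\},\tag{14}$$
where $\chi$ is a fixed analytic function with $\chi(0)=0$.

**(a)** Put $\varepsilon_n=n^{-1/k}$ and $x=\varepsilon_ny$. For small $\eta$, we have $\psi_n\le-\frac A2y^{2k}+C|y|^k$. Taylor's formula gives the second condition in (13), with $V=Ay^{2k}-\mathbf 1_{j=k}By^k$. The mesh $n^{1/k}/N$ is $O(\varepsilon_n)$.

For $k\ge2$, both the mesh and $1/n$ are $O(\varepsilon_n^2)$. Keeping one more Taylor term in the same argument gives
$$\Delta_n^{-1}P(n^{1/k}X=y)=\varphi(y)\Big\{1+\varepsilon_n\Big(Q(y)-\int Q\varphi\Big)\Big\}+O(\varepsilon_n^2e^{-|y|}),\tag{15}$$
where $\varphi$ is the limit density and
$$Q(y)=\frac{L^{(2k+1)}(p_*)}{2(2k+1)!}y^{2k+1}+\frac{g_1^{(k+1)}(p_*)}{(k+1)!}y^{k+1}+\chi'(0)y .$$
If $Q\ne0$, summing (15) shows that the two distribution functions differ by at least $c\varepsilon_n$ on a fixed interval. This gives both lower bounds.

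**(b)** Put $x=n^{-1/j}y$. Then $\psi_n\le\frac B2y^j$. The contribution of $L$ is $O(n^{2-2k/j}y^{2k})=O(n^{-2/j}y^{2k})$. So (13) holds with $V=-By^j$ and $\varepsilon_n=n^{-1/j}$.

**(c)** By reflection, assume $\varsigma=1$ and $B>0$. On $(0,\eta]$, the ratio $-L'(p_*+x)/g_1'(p_*+x)$ is increasing. It is asymptotic to $\frac{4kA}{jB}x^{2k-j}$ as $x\to0$. So $\psi_n'$ has a unique zero $x_n$ there, with the stated asymptotics.

Put $M=nx_n^j\asymp n^{2(k-j)/(2k-j)}$. Locally uniformly on $[0,\infty)$, together with three derivatives,
$$M^{-1}\psi_n(x_nz)\longrightarrow B\Big(z^j-\frac j{2k}z^{2k}\Big).$$
The limit has a unique maximum at $z=1$, which is nondegenerate. On the whole range, the left side is at most $2Bz^j-cz^{2k}$. It follows that
$$\psi_n(x_nz)-\psi_n(x_n)\le-cM(z-1)^2 .$$

Let $y=|\psi_n''(x_n)|^{1/2}(x-x_n)$, so that $|y|\asymp M^{1/2}|z-1|$. For $|z-1|\le\frac12$,
$$\psi_n(x)-\psi_n(x_n)=-y^2/2+O(M^{-1/2}|y|^3),\qquad\chi(x)-\chi(x_n)=O(M^{-1/2}|y|).$$
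The mesh is $O(M^{1/2}/(n^2x_n))=O(M^{-1/2})$. So (13) holds with $\varepsilon_n\asymp M^{-1/2}$.

If $j$ is odd, then $\psi_n\le0$ for $x\le0$, whereas $\psi_n(x_n)\ge cM$. That side therefore has probability $O(n^2e^{-cM})$. ∎

### Proof of Theorem 4

**(a)** This is the total weight in (14) when $k=1$. There $\Delta_n=n/N$ and $V(y)=|L''|y^2/4-g_1'y$, so
$$\int e^{-V}=\sqrt{4\pi/|L''|}\,\exp\big(g_1'^2/|L''|\big).$$

**(b)** The coefficient of $\tau(\triangle,G)$ is $\frac\alpha3(1-\frac2n)$. Hence $\lambda=\alpha p^2q$, $b=\alpha$, and
$$L''=-\frac{1-2\lambda}{pq},\qquad g_1=-\frac{\alpha p^3}3-\frac{\log(1-\lambda)+\lambda}2+\frac{\lambda^2q}{12p}.$$

At the two maximizers, $\lambda_\pm\le\frac12$, while $\lambda>\frac12$ somewhere between them. Since $\lambda$ is unimodal with its peak at $2/3$, we get $p_-<2/3<p_+$. Both maxima are nondegenerate, because $L''=0$ at a maximum forces $L'''=0$ and hence $p=2/3$.

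Put $D=\alpha(p_+^3-p_-^3)$. As $q_+/p_+<\frac12$,
$$\lambda_+-\lambda_-\le\alpha q_+(p_+^2-p_-^2)\le\frac{q_+}{p_+}D\le\frac D2 .$$
On $[0,\frac12]$, the function
$$x\mapsto-\tfrac12(\log(1-x)+x)+\frac{x^2q_+}{12p_+}$$
has derivative between $0$ and $\frac{13}{24}$. Since also $q_-/p_->q_+/p_+$,
$$g_1(p_+)-g_1(p_-)\le-\frac D3+\frac{13}{24}\cdot\frac D2=-\frac D{16}.$$
Now apply (a). Adding $\gamma_1/n$ to $\gamma$ adds $\gamma_1p/2$ to $g_1$, which proves the last assertion. ∎

### Proof of Corollary 6

Condition (S) holds by Proposition 2. Here $a=4\theta$ and $b=0$. Up to a constant, $T_{\dot\beta}(p)=-\theta t^2$. This gives the formulas for $L$ and $g_1$.

A degenerate maximum requires $L'''=h'''=0$. This forces $p=\frac12$ and then $(\theta,\gamma)=(\frac12,0)$. At all other parameters, Theorem 5(a) applies with $k=1$. The mean is $2g_1'/|L''|$ and the variance is $2/|L''|$, where
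$$g_1'=-\frac{2\theta t}{1-\lambda},\qquad|L''|=\frac{4(1-2\lambda)}{1-t^2}.$$

At $(\frac12,0)$ we have $k=j=2$, $A=\frac23$ and $B=-2$. The polynomial $Q$ in (15) is odd, and the law of $X$ is symmetric under complementing the graph. Hence $Q=0$, and (15) gives the rate $\varepsilon_n^2=1/n$. ∎

### Proof of Theorem 7

**(a)** Take finitely many patterns $F$ with $e(F)\ge2$. Add all their nonempty subgraphs to the list, with coefficient zero; this does not change $\kappa$. Expanding $\tau(F,G-p)$ shows that changing $c_F$ by $z_F$, with the other coefficients fixed, corresponds to a change of $\beta$ of size $O(|z_F|)$.

Take $z_F=y_F/\sqrt n$ with $y$ fixed. By (2) and Theorem 1,
$$\log E\exp\Big\{\frac N{\sqrt n}\sum_Fy_F\,\tau(F,\xi)\Big\}=\sqrt n\;y\cdot\nabla f_1+\tfrac12\,y^{\mathsf T}(\nabla^2f_1)\,y+o(1),$$
where derivatives are taken in the variables $c_F$. The only entries of the Hessian that do not vanish are
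$$\frac{\partial^2f_1}{\partial c_\wedge^2}=\frac{(pq)^2}{2(1-\lambda)^2},\qquad\frac{\partial^2f_1}{\partial c_\triangle^2}=\frac32(pq)^3 .$$
Convergence of moment generating functions gives the joint Gaussian limit. It also gives $n^{3/2}\tau(F,\xi)\to0$ in probability for every other $F$. Expanding $\tau(H,p+\xi)$ finishes the proof.

**(b)** By Theorem 5, $e(G)/N=p+O_P(1/n)$. The two statistics in (a) then determine $a$ and $b$ with error $O_P(n^{-1/2})$. In particular, models with different triples are asymptotically singular.

Suppose the triples agree. Write both models with a common list of patterns, with parameters $\beta(n)$ and $\tilde\beta(n)$. For large fixed $K$, the window $|m-Np|\le Kn$ carries all but an arbitrarily small part of both edge-count laws. By Theorem 5, both laws give each $m$ in this window probability $\Theta(1/n)$.

Fix such an $m$. Let $\Lambda$ be the conditional likelihood ratio of the second model to the first, and put $\beta^s=(1-s)\beta(n)+s\tilde\beta(n)$. Then
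$$E\Lambda^{1+\epsilon}=\frac{Z_{n,m}(\beta^{1+\epsilon})\,Z_{n,m}(\beta^0)^{\epsilon}}{Z_{n,m}(\beta^1)^{1+\epsilon}} .$$
Since $\mathcal R$ is open, Theorem 1 applies to all three factors when $\epsilon>0$ is small. The binomial coefficients and the $T$ terms cancel exactly. The three values of $f_1$ agree up to $O(1/n)$, because $a$ and $b$ are linear in $\beta$.

Thus $E\Lambda^{1+\epsilon}=O(1)$, uniformly in the window. Hölder's inequality gives contiguity in one direction, and exchanging the models gives the other. ∎
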